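\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Long-range correlations in nonlinear diffusive lattice gases arbitrarily far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the long-range density correlations of a steady diffusive state from the microscopic dynamics, for gradient lattice gases whose diffusion coefficient depends on density and position. Neither the nonlinearity nor the imposed density difference has to be small. In dimensions $d\le3$ we prove that all static correlation functions of the density field converge to those of fluctuating hydrodynamics. In every dimension the same covariance governs moderate deviations.
\end{abstract}

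\maketitle

\section{Introduction}

A steady diffusive current can correlate the density over the whole sample. Most of what is known about this effect comes from macroscopic theories. Using a linearized Langevin equation, Pagonabarraga and Rub\'{\i} \cite{PR} found a correlation proportional to $|\nabla n|^2/r^{d-2}$, to first order in the density dependence of the diffusion coefficient. For ideal particles in a weakly inhomogeneous medium they found none. Covariance equations for general transport coefficients follow from fluctuating hydrodynamics \cite{Spo} and from macroscopic fluctuation theory \cite{MFT,Gar}. For lattice gases with nonlinear diffusion, the steady profile \cite{ELS} and its large deviations \cite{LD} have been obtained rigorously, but these results are too coarse to determine a covariance.

Microscopic derivations of the fluctuations are of two kinds. The first kind uses a linear equation for the mean density, or an exact solution. This covers simple exclusion \cite{Spo,LMO}, its weakly asymmetric version \cite{DELO}, the harmonic process \cite{RT} and exclusion with energy \cite{DC}. The zero-range process has nonlinear diffusion, but its steady state is a product measure \cite{GNR}.

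The second kind uses the relative entropy method \cite{Yau}, as sharpened by Jara and Menezes \cite{JM}. Landim and Sethuraman \cite{LS} have recently obtained the fluctuations of nonlinear gradient lattice gases in $d\le3$. They work on a torus over finite times, and they assume that the initial fluctuations converge. Their bounds grow exponentially in time, so they give no access to a driven steady state. The entropy method has reached the steady state of a reaction-diffusion model with a sufficiently weak nonlinearity \cite{GJMM}; see also \cite{Zhao} for moderate deviations in that model. To our knowledge, the long-range correlations predicted for a density-dependent diffusion coefficient have not been derived from a particle dynamics.

Here we give such a derivation, for arbitrary reservoir densities. The models realize every positive polynomial diffusion coefficient, in an arbitrary smooth medium. Let $N$ be the linear size, $X$ the deviation of the density from the hydrodynamic profile summed against a test function, and $N^d\cC$ the variance of $X$ predicted by fluctuating hydrodynamics. We prove that, in the steady state and for all real $\lambda$,
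\[
\Big|\log\av{e^{\lambda X}}-\tfrac12\lambda^2N^d\cC\Big|\le C|\lambda|\,(R+\lambda^2N^d),
\]
where $R$ is of order $1$, $\log N$ and $N^{d-2}$ for $d=1$, $d=2$ and $d\ge3$. For $d\le3$ the right-hand side vanishes on the scale $\lambda\sim N^{-d/2}$ of typical fluctuations.

Section II defines the models and gives exact equations for their fluctuations. Section III bounds the nonlinear terms of these equations in the steady state. The correlation functions are obtained in Sec.~IV, and Sec.~V discusses their origin and the scope of the result.

\section{Diffusive systems}

The system occupies the slab $\Omega=(0,1)\times\mathbb T^{d-1}$, which is periodic along the plates. The lattice is $\Lambda=\{1,\dots,N-1\}\times(\mathbb Z/N\mathbb Z)^{d-1}$, with unit vectors $e_i$, translations $\tau_x$ and occupation numbers $\eta_x\in\{0,1\}$. The reservoirs have densities $n_\pm\in(0,1)$.

We write every local function as a polynomial of degree at most one in each $\eta_x$. In it we set $\eta_x=n_-$ for $x_1\le0$ and $\eta_x=n_+$ for $x_1\ge N$. This amounts to averaging over reservoirs that remain in equilibrium.

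\subsection{Model A}

In a homogeneous medium, the sites $x$ and $x+e_i$ exchange their contents at a rate proportional to $\tau_xc_i$. Each $c_i$ is a strictly positive local function that does not depend on $\eta_0$ or $\eta_{e_i}$. We assume the gradient condition
\begin{equation}
c_i\,(\eta_0-\eta_{e_i})=h_i-\tau_{e_i}h_i \label{grad}
\end{equation}
with local functions $h_i$. We also assume that the value $D(n)$ of $c_i$ at the constant configuration $\eta\equiv n$ is the same for all $i$.

Differentiate (\ref{grad}) at $\eta\equiv n$. Since $h_i$ depends on finitely many sites, we find
\begin{equation}
\frac{\partial h_i}{\partial\eta_z}\Big|_{\eta\equiv n}=D(n)\,\delta_{z,0}. \label{dh}
\end{equation}
After adding a constant, $h_i$ therefore equals $\Phi(n)=\int_0^nD$ at $\eta\equiv n$. The compressibility is $\chi(n)=n(1-n)$ and the mobility is $\sigma=\chi D$.

The linear law of model A in \cite{PR} is obtained from
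\begin{equation}
c_i=1+\tfrac a2(\eta_{-e_i}+\eta_{2e_i}),\qquad D(n)=1+an,\qquad a>-1, \label{lin}
\end{equation}
for which $h_i=\eta_0+\frac a2(\eta_{-e_i}\eta_0+\eta_0\eta_{e_i}-\eta_{-e_i}\eta_{e_i})$.

More general rates are built as in \cite{Nah}. Fix $a_0,\dots,a_m>0$. Let $c_i$ be the mean of $a_k$ over the $m+1$ segments of $m+2$ sites along $e_i$ that contain the bond, where $k$ counts the particles of the segment outside the bond. Up to gradients, the segments can be translated onto a common one. The current then telescopes to a multiple of $F(\eta_0+\dots+\eta_m)-F(\eta_1+\dots+\eta_{m+1})$, with $F(k+1)-F(k)=a_k$, so (\ref{grad}) holds. Here $D=\sum_ka_k\binom mkn^k(1-n)^{m-k}$. By Bernstein's theorem, every polynomial that is positive on $[0,1]$ has this form.

\subsection{Model B}

An inhomogeneous medium is described by a smooth function $\kappa>0$ on $\overline\Omega$. We keep the rates $c_i$ general, so model A is the case $\kappa=1$ and both models are treated together.

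Consider the bonds $b=(x,y)$, $y=x+e_i$, with at least one end in $\Lambda$. Put $c_b=\tau_xc_i$ and $\kappa_b=\kappa((x+y)/2N)$. If both ends lie in $\Lambda$, the configuration $\eta^b$ is obtained by exchanging them, at rate $w_b=N^2\kappa_bc_b$. Otherwise $\eta^b$ is obtained by flipping the end in $\Lambda$, at rate
\[
w_b=N^2\kappa_bc_b\,[\eta_x(1-\eta_y)+\eta_y(1-\eta_x)].
\]
With $\nabla_bF=F(\eta^b)-F(\eta)$, the generator and the noise strength are
\begin{equation}
LF=\sum_bw_b\nabla_bF,\qquad \Gamma(F)=\sum_bw_b(\nabla_bF)^2 .
\end{equation}
The process is irreducible. We denote its steady state by $\mu$, and averages over the stationary process by $\av{\cdot}$.

The hydrodynamic profile $\bar n$ is the solution of
\begin{equation}
\nabla\cdot\kappa\nabla\Phi(\bar n)=0 \label{prof}
\end{equation}
that equals $n_\pm$ on the plates. It is smooth and lies between $n_-$ and $n_+$. The linearized evolution of test functions is generated by
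\begin{equation}
\cA\varphi=D(\bar n)\,\nabla\cdot\kappa\nabla\varphi
\end{equation}
with Dirichlet conditions. This operator is self-adjoint for the weight $1/D(\bar n)$. It has a complete set of smooth eigenfunctions, $\cA u_k=-\theta_ku_k$, with $0<\theta_1\le\theta_2\le\cdots$.

\subsection{Equations for the fluctuations}

Put $n_x=\bar n(x/N)$ in $\Lambda$ and $n_x=n_\pm$ in the reservoirs, and define
\[
\xi_x=\eta_x-n_x,\qquad \omega_x=\frac{\xi_x}{\chi(n_x)},\qquad X(\varphi)=\sum_{x\in\Lambda}\varphi(x/N)\,\xi_x .
\]
Let $\nu$ be the product measure with densities $n_x$, and let $E$ denote its expectation. Throughout, $N$ is large, and the constants $C$ do not depend on $N$ or on the quantities $t$ and $g$ introduced below. Set
\begin{equation}
R=N^{d-2}\sum_{k=1}^Nk^{1-d},\qquad t_0=(R/N^d)^{1/2}.
\end{equation}
Then $R\ge1$ and $1/N\le t_0\le1$.

Every function of $\eta$ has a unique expansion $\sum_{A\subset\Lambda}a_A\xi_A$, where $\xi_A=\prod_{x\in A}\xi_x$. Fix a length $\ell_0$ that is large compared with the range of the $c_i$ and $h_i$. For $t\ge t_0$, let $\cV_t$ be the set of functions with $a_A=0$ when $\operatorname{diam}A>\ell_0$, with $|a_A|\le1$ when $|A|\ge2$, and with
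\begin{equation}
|a_\emptyset|\le t^2N^d,\qquad |a_{\{x\}}|\le t+\mathbf 1\{x\text{ is within }\ell_0\text{ of a reservoir}\}. \label{class}
\end{equation}
We write $\cV=\cV_{t_0}$. These sets will contain all the terms that fluctuating hydrodynamics discards.

Let $\Delta_i$ be the lattice version of $\partial_i\kappa\partial_i$, with conductances $N^2\kappa_b$. By (\ref{grad}), $L\eta_x=\sum_i\Delta_i\tau_xh_i$, where $\Delta_i$ acts on $x$. The left side of (\ref{grad}) vanishes on bonds inside a reservoir. Hence $\tau_xh_1=\Phi(n_\pm)$ exactly on the planes $x_1=0,N$. Moreover $\sum_i\Delta_i\Phi(n_x)=O(N^{-2})$ by (\ref{prof}). If $\varphi$ vanishes on the plates, summation by parts gives
\begin{equation}
LX(\varphi)=\sum_{x,i}(\Delta_i\varphi)_x\,[\tau_xh_i-\Phi(n_x)]+O(N^{d-2}), \label{LX0}
\end{equation}
where the last term does not depend on $\eta$. By (\ref{dh}), the bracket has a constant term $O(N^{-2})$. Its linear term is $D(n_x)\xi_x$, up to coefficients $O(1/N)$. Therefore
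\begin{equation}
LX(\varphi)-X(\cA\varphi)\in C\|\varphi\|_{C^3}\,\cV . \label{LX}
\end{equation}
Since $(\nabla_bX)^2=[\varphi(y/N)-\varphi(x/N)]^2(\eta_x-\eta_y)^2$ on interior bonds, we also have
\begin{equation}
\Gamma(X(\varphi))=2N^d\int_\Omega\kappa\,\sigma(\bar n)|\nabla\varphi|^2+O(N^{d-1})+\sum_{A\ne\emptyset}O(1)\,\xi_A . \label{GX}
\end{equation}
Here $\operatorname{diam}A\le\ell_0$, and the implied constants are at most $C\|\varphi\|_{C^2}^2$.

The failure of $\nu$ to be stationary is measured by $W=L^*1$, where $L^*$ is the adjoint in $L^2(\nu)$. For $b=(x,y)$ define
\begin{equation}
J_b=\omega_x-\omega_y+(n_x-n_y)\,\omega_x\omega_y . \label{J}
\end{equation}
Inspection of the states of the bond, whether interior or in contact with a reservoir, shows that
\begin{equation}
(J_b\nu)(\eta^b)=-(J_b\nu)(\eta),\qquad W=N^2\sum_b\kappa_b(n_y-n_x)\,c_bJ_b . \label{odd}
\end{equation}
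Now $J_b=(\eta_x-\eta_y)/\chi(n_x)+O(1/N)$. Use (\ref{grad}) and sum by parts once. The boundary terms are constants, so $W$ is a constant plus a sum over sites of bounded local functions.

In the expansion of $W$, the constant term is $EW=0$. The coefficient of $\xi_x$ is
\[
\frac{E[L\eta_x]}{\chi(n_x)}=\frac1{\chi(n_x)}\sum_i\Delta_iE[\tau_xh_i].
\]
It is $O(1)$ everywhere, because $E[\tau_xh_i]-\Phi(n_x)=O(N^{-2})$. Away from the reservoirs this difference is $N^{-2}$ times a function of $x/N$ with bounded derivatives, so there the coefficient is $O(N^{-2})$. We conclude that
\begin{equation}
W\in C\,\cV. \label{W}
\end{equation}

\section{Nonlinear terms}

For a function $g\ge0$ write $\av F_g=E[Fg^2]$ and $\cE(g)=E\,\Gamma(g)$. We normalize $Eg^2=1$ and abbreviate $\cE=\cE(g)$. Inequalities that are homogeneous in $g$ hold without the normalization. We first derive bounds valid for every $g$, and then apply them to the steady state.

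\subsection{Elementary bounds}

Suppose that $x$ is at distance $d_x$ from the nearer reservoir. To flip $\eta_x$, carry it along its line in the direction $\pm e_1$ to the reservoir, flip it there, and carry it back. Each intermediate configuration is a one-to-one function of $\eta$. Its $\nu$-weight is comparable to that of $\eta$, because $\log[n_x/(1-n_x)]$ has bounded variation along the line. If $\nabla_x$ denotes the change under the flip, the Schwarz inequality gives
\begin{equation}
E(\nabla_xg)^2\le C\,d_xN^{-2}\,\cE_{\rm line}, \label{flip}
\end{equation}
where $\cE_{\rm line}$ is the contribution of that line to $\cE$.

Since $\xi_x\nu$ is odd under the flip, $|\av{\xi_x}_g|\le C[E(\nabla_xg)^2]^{1/2}$. The linear part of any $V\in\cV_t$ thus obeys
\begin{equation}
\sum_x|a_{\{x\}}\av{\xi_x}_g|\le C\sum_{\rm lines}(tN^{1/2}+N^{-1})\,\cE_{\rm line}^{1/2}\le C(t^2N^d\cE)^{1/2}. \label{linear}
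\end{equation}

The logarithmic Sobolev inequality for product measures \cite{Gro} reads $\av{\log g^2}_g\le C\sum_xE(\nabla_xg)^2$. Together with (\ref{flip}) and the entropy inequality, it gives
\begin{equation}
\av{\log g^2}_g\le C\cE,\qquad \av F_g\le\beta^{-1}\big(C\cE+\log Ee^{\beta F}\big)\quad(\beta>0). \label{ent}
\end{equation}
For $d=1$, an inequality of the first type appears in \cite{GJMM2}.

Call a vector $Z$ a \emph{local family} if $Z_j=O(1)\xi_{A_j}$, where the sets $A_j$ are nonempty, have diameter at most $\ell_0$, and cover each site a bounded number of times. Such a family splits into a bounded number of families of independent centered variables. The inequalities of H\"older and Hoeffding then give $Ee^{v\cdot Z}\le e^{C|v|^2}$ for all vectors $v$.

Let $T$ be a matrix with operator norm at most $\tau$ and Hilbert--Schmidt norm $\|T\|_2$. Writing $e^{\beta|TZ|^2}$ as a Gaussian integral, we obtain
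\begin{equation}
Ee^{\beta|TZ|^2}\le\det(1-4C\beta\,TT^{\rm t})^{-1/2}\le e^{4C\beta\|T\|_2^2}\qquad(8C\beta\tau^2\le1). \label{gauss}
\end{equation}
By (\ref{ent}), it follows that
\begin{equation}
\av{|TZ|^2}_g\le C(\tau^2\cE+\|T\|_2^2). \label{sq}
\end{equation}

Let $Z'$ be a second local family, with sets $A'_k$, and suppose that $T_{kj}=0$ whenever $A'_k$ meets $A_j$. We decouple the two families as in \cite{RV}. Let $I$ be a uniformly random subset of $\Lambda$, and put
\[
\tilde Z_j=2^{|A_j|}Z_j\mathbf 1\{A_j\subset I\},\qquad \tilde Z'_k=2^{|A'_k|}Z'_k\mathbf 1\{A'_k\cap I=\emptyset\}.
\]
The average of $\tilde Z'\cdot T\tilde Z$ over $I$ is $Z'\cdot TZ$. For fixed $I$ the two new families are independent, so $Ee^{\beta\tilde Z'\cdot T\tilde Z}\le Ee^{C\beta^2|T\tilde Z|^2}$. Take $\beta$ to be a small multiple of $1/\tau$. Jensen's inequality, (\ref{gauss}) and (\ref{ent}) give
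\begin{equation}
\av{Z'\cdot TZ}_g\le C(\tau\cE+\|T\|_2^2/\tau). \label{bil}
\end{equation}

\subsection{Short wavelengths}

Let $U_k=N^{-d}X(u_k)$ and $|U|^2=\sum_{k\le K}U_k^2$. We show that for every $\delta>0$ there are $K$ and $C_\delta$ such that
\begin{equation}
\av V_g\le\delta\cE+C_\delta N^d\av{|U|^2+t^2}_g\qquad\text{for all }V\in\cV_t. \label{short}
\end{equation}
The argument uses the flows and the integration by parts of \cite{JM}. The difference is that we run the flow up to a macroscopic length and use operator norms. This leaves only finitely many modes outside the small term $\delta\cE$.

The constant and linear parts of $V$ are covered by (\ref{class}) and (\ref{linear}). In each remaining monomial, single out a site $x$ with the largest first coordinate. It then suffices to treat finitely many sums $\sum_xZ_x\omega_x$, where $Z_x=O(1)\xi_{x+A_0}$ and $A_0$ is a fixed nonempty subset of $\{z_1\le0\}\setminus\{0\}$.

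A flow from a measure $m$ to a measure $m'$ on $\mathbb Z^d$ is a function $\psi$ on bonds such that $\sum_z(m-m')_zF_z=\sum_{b=(y,z)}\psi_b(F_y-F_z)$ for all $F$. Let $\pi_k$ be the uniform measure on $\{0,\dots,k-1\}^d$. Enlarging the cube one direction at a time gives a flow from $\pi_k$ to $\pi_{k+1}$ bounded by $Ck^{-d}$. Its convolution with $\pi_k+\pi_{k+1}$ is a flow from $\pi_k*\pi_k$ to $\pi_{k+1}*\pi_{k+1}$. This flow has the same bound and lives in $\{0,\dots,2k\}^d$.

Sum these flows over $k<\ell=\lfloor\delta N\rfloor$, with $\delta$ small. Shift the sum by $e_1$ and add a unit flow on the bond $(0,e_1)$. The result is a flow $\psi$ from the origin to the shift $m$ of $\pi_\ell*\pi_\ell$. It uses no bond that meets $A_0$, and
\[
\sum_b|\psi_b|\le C\ell,\qquad \sum_b\psi_b^2\le C\sum_{j\le k\le\ell}k^{-d}=C\sum_{k\le\ell}k^{1-d}.
\]
The matrix $T_{bx}=\psi_{b-x}/N$ therefore has operator norm at most $C\delta$, and $\|T\|_2^2\le CR$.

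For $b=(y,z)$ put $Z'_b=N(n_z-n_y)\omega_y\omega_z$. Recall that $\omega$ vanishes in the reservoirs. Equation (\ref{J}) gives
\begin{equation}
\sum_xZ_x\omega_x=N\sum_b(TZ)_bJ_b+Z'\cdot TZ+\sum_{x,z}Z_x\,m_z\,\omega_{x+z}. \label{three}
\end{equation}

In the first term, $(TZ)_b$ does not depend on the sites of $b$. By (\ref{odd}) and (\ref{sq}), the average of this term is
\[
-\frac N2\sum_bE\big[(TZ)_bJ_b\nabla_b(g^2)\big]\le\delta\cE+\frac C\delta\av{|TZ|^2}_g\le C\delta\cE+\frac{CR}\delta .
\]
The second term has the same bound, by (\ref{bil}).

The third term equals $M_1Z\cdot M_2\xi$, where
\[
(M_1Z)_z=\sum_x\pi_\ell(z-x)Z_x,\qquad (M_2\xi)_z=\sum_y\pi_\ell(y-z-e_1)\,\omega_y .
\]
It is at most $\delta|M_1Z|^2+\delta^{-1}|M_2\xi|^2$, and (\ref{sq}) gives $\av{|M_1Z|^2}_g\le C(\cE+\delta^{-d})$.

The matrix $N^dM_2$ discretizes the kernel $\delta^{-d}\mathbf 1\{r'-r\in[0,\delta)^d\}/\chi(\bar n(r'))$. Since the $u_k$ are complete, this kernel is within $\delta$ in $L^2$ of a finite sum $\sum_{k\le K}a_k(r)u_k(r')$, with continuous, compactly supported $a_k$. By convergence of Riemann sums,
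\[
(M_2\xi)_z=\sum_{k\le K}a_k(z/N)\,U_k+(M_3\xi)_z,\qquad\|M_3\|_2\le2\delta .
\]
Applying (\ref{sq}) to $M_3$, we get $\av{|M_2\xi|^2}_g\le C_\delta N^d\av{|U|^2}_g+C\delta^2(\cE+1)$.

In all three terms the coefficient of $\cE$ is at most $C\delta$, with $C$ independent of $\delta$. Since $1\le R\le t^2N^d$, this proves (\ref{short}).

By (\ref{sq}) we have $N^d\av{|U|^2}_g\le C(\cE+1)$. Using (\ref{short}) for one fixed $\delta$, we therefore also get
\begin{equation}
|\av V_g|\le C\big[\cE(g)+R\av1_g\big]\qquad\text{for all }V\in\cV. \label{crude}
\end{equation}

\subsection{Long wavelengths}

The constant $C_\delta$ in (\ref{short}) is not small, and we compensate for it with a Lyapunov function. For any $K$ and $\delta>0$ we construct $Q\ge0$ such that
\begin{equation}
\av{LQ+N^d|U|^2}_g\le\delta\cE+CR,\qquad \av{Q+\Gamma(Q)}_g\le C(\cE+1),\qquad|\nabla_bQ|\le C. \label{long}
\end{equation}

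\emph{Local equilibrium.} We need a form of the replacement lemma of \cite{GPV}. Divide $\Omega$ into cubes of side $\varepsilon$, and subdivide these into cubes of side $\varepsilon'$. Let $\eta^\varepsilon(r)$ be the mean of $\eta_x$ over the large cube containing $r$. For a local function $h$, let $h^{\varepsilon'}(r)$ be the mean of $\tau_xh$ over the small cube containing $r$, and let $h(n)$ be its value at $\eta\equiv n$. With $\|\cdot\|$ the norm of $L^2(\Omega)$, we claim that
\begin{equation}
\av{\|h^{\varepsilon'}-h(\eta^\varepsilon)\|^2}_g\le C\varepsilon\,(1+N^{-d}\cE)^{1/2}+o(1). \label{repl}
\end{equation}
Here $C$ is independent of $\varepsilon$ and $\varepsilon'$, and $o(1)$ vanishes as $N\to\infty$, uniformly in $g$.

To prove this, assign to a permutation of sites the Hellinger distance between the measure $g^2\nu$ and its image. This distance is subadditive under composition. Twice its value bounds the change in the average of any monomial in $\eta$. Let $\mathsf d_b$ be its value for the exchange across an interior bond. Since $\nu(\eta^b)/\nu(\eta)=1+O(1/N)$, we have
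\[
\sum_b\mathsf d_b^2\le CN^{-2}(\cE+N^d).
\]

It suffices to take for $h$ a monomial of degree $k$. Expand the square in (\ref{repl}) and average over $r$ in one large cube. This gives three terms, with coefficients $1,-2,1$. Each is the mean of a product of $2k$ occupation numbers at random sites. Outside an event of probability $o(1)$, these sites are distinct and lie in the cube. Each of them takes a given value with probability at most $C(\varepsilon N)^{-d}$.

Transpose these sites with $2k$ independent uniform sites of the cube. The three terms then coincide up to $o(1)$, and they cancel. Each transposition is a product of exchanges along a path that adjusts one coordinate at a time, with each bond used at most twice. The path contains a given bond with probability at most $C(\varepsilon N)^{1-d}$. After averaging over the large cubes, the total error is at most $C\varepsilon N^{1-d}\sum_b\mathsf d_b+o(1)$. The Schwarz inequality gives (\ref{repl}).

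\emph{Relaxation of macroscopic deviations.} Let $v_k$ be the orthonormal Dirichlet eigenfunctions of $-\nabla\cdot\kappa\nabla$, with eigenvalues $\gamma_k\ge\gamma_1>0$. Let $\Pi$ be the projection on the first $K'$ of them. With sums over $k\le K'$, put
\[
\zeta_k=N^{-d}X(v_k),\qquad\zeta=\sum_k\zeta_kv_k,\qquad\phi=\sum_k\frac{\zeta_kv_k}{\gamma_k},\qquad q=\sum_k\frac{\zeta_k^2}{\gamma_k}.
\]
Thus $q$ is a truncated squared $H^{-1}$ norm of the density deviation. The use of this norm in hydrodynamic limits is classical; see \cite{GOVW}.

The amplitudes $U_k$ and $\zeta_k$ are bounded. They change by $O(N^{-d-1})$ in every jump, because $u_k$ and $v_k$ vanish on the plates. For a smooth function $F$ of finitely many amplitudes, $LF$ therefore obeys the chain rule up to $O(N^{-d})$. Also $\Gamma(F)=O(N^{-d})$, so that
\begin{equation}
\cE(gF)\le2\,(\sup F^2)\,\cE(g)+O(N^{-d}). \label{prod}
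\end{equation}

Fix $\varepsilon$. The function $\rho=\eta^\varepsilon-\bar n$ stays in a bounded subset of a finite-dimensional space. Hence $\|\rho-\Pi\rho\|\le\varepsilon$ for all large $K'$. Given such a $K'$, take $\varepsilon'$ small and then $N$ large. By (\ref{LX0}) and the smoothness of the $v_k$, every configuration then satisfies
\[
\|\zeta-\Pi(\eta^{\varepsilon'}-\bar n)\|\le\varepsilon,\qquad
Lq\le2\sum_i\int_\Omega\partial_i(\kappa\partial_i\phi)\,[h_i^{\varepsilon'}-\Phi(\bar n)]+\varepsilon .
\]
In particular $\|\zeta\|\le2$. Since $\nabla\cdot\kappa\nabla\phi=-\zeta$, elliptic regularity gives $\|\partial_i(\kappa\partial_i\phi)\|\le C$, uniformly in $K'$.

Define
\[
\mathsf e=\varepsilon+\|\eta^{\varepsilon'}-\eta^\varepsilon\|+\sum_i\|h_i^{\varepsilon'}-\Phi(\eta^\varepsilon)\|.
\]
Then $\|\zeta-\rho\|\le2\mathsf e$. Because $\Phi'=D>0$, we obtain
\[
Lq\le-2\int_\Omega\rho\,[\Phi(\bar n+\rho)-\Phi(\bar n)]+C\mathsf e\le-2(\min D)\|\zeta\|^2+C\mathsf e\le-c_0q+C\mathsf e,
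\]
with $c_0=2\gamma_1\min D$. By (\ref{repl}), $\av{\mathsf e}_g\le C\varepsilon^{1/2}(1+N^{-d}\cE)$. Thus, for every $\delta'>0$ and every sufficiently large $K'$, we have for large $N$
\begin{equation}
N^d\av{Lq+c_0q}_g\le\delta'\big[\cE(g)+N^d\av1_g\big]. \label{macro}
\end{equation}

\emph{Construction of $Q$.} The error in (\ref{macro}) is of order $N^d$, so we use this inequality only where the deviation is macroscopic. Expanding $u_k$ in the $v_j$ gives
\[
|U_k|\le\Big(q\int_\Omega\kappa|\nabla u_k|^2\Big)^{1/2}+\|u_k-\Pi u_k\|+o(1).
\]
Hence for each $\varrho\in(0,1)$ there is $\varrho'>0$, the same for all large $K'$, such that $q\le2\varrho'$ implies $|U|\le\varrho$ when $N$ is large. Let $\vartheta$ be a smooth function with values in $[0,1]$, equal to $0$ below $\varrho'$ and to $1$ above $2\varrho'$. Define
\begin{equation}
Q=N^d\Big[\sum_{k\le K}\frac{U_k^2}{\theta_k}+C_1\int_0^q\vartheta^2\Big].
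\end{equation}
Write $\vartheta$ for $\vartheta(q)$, and $C_K$ for constants that depend only on $K$ and the model. By (\ref{LX}),
\[
LQ=-2N^d|U|^2+\sum_{k\le K}U_kV_k+C_1N^d\vartheta^2Lq+O(1),\qquad V_k\in C_K\cV .
\]

Split $U_k=\vartheta^2U_k+F_k$, so that $|F_k|\le\varrho$. For the first part use $|U_kV_k|\le C_KN^d$. For the second write
\[
\av{F_kV_k}_g=\av{V_k}_{g\sqrt{2\varrho+F_k}}-2\varrho\av{V_k}_g
\]
and apply (\ref{crude}) and (\ref{prod}). The result is
\begin{equation}
\sum_{k\le K}\av{U_kV_k}_g\le C_K\big(N^d\av{\vartheta^2}_g+\varrho\,\cE+R\big)+o(1). \label{p1}
\end{equation}
Next apply (\ref{macro}) to $g\vartheta$, on whose support $q\ge\varrho'$. With (\ref{prod}), this gives
\begin{equation}
N^d\av{\vartheta^2Lq}_g\le-(c_0\varrho'-\delta')N^d\av{\vartheta^2}_g+2\delta'\cE+o(1). \label{p2}
\end{equation}

Take $C_K$ from (\ref{p1}) and choose the parameters in the following order: $\varrho\le\delta/(2C_K)$, then $\varrho'$, then $C_1=2C_K/(c_0\varrho')$, then $\delta'\le\min\{c_0\varrho'/2,\ \delta/(4C_1)\}$, and finally $K'$. In the sum of (\ref{p1}) and $C_1$ times (\ref{p2}), the coefficient of $N^d\av{\vartheta^2}_g$ is then nonpositive. This proves the first bound in (\ref{long}).

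The gradient of $Q/N^d$ with respect to the amplitudes vanishes at the origin. Hence $|\nabla_bQ|\le C/N$ and $Q+\Gamma(Q)\le C(1+N^d|U|^2+N^d\|\zeta\|^2)$. With (\ref{sq}), this gives the other two bounds.

\subsection{The steady state}

Apply (\ref{short}) to $W+V$, using (\ref{W}). Then multiply $Q$ by the resulting coefficient of $N^d|U|^2$, taking $\delta$ in (\ref{long}) small enough. This gives a function, again called $Q$, that satisfies the last two bounds in (\ref{long}) and
\begin{equation}
\av{W+V+LQ}_g\le\tfrac14\cE+Ct^2N^d\qquad\text{for all }t\ge t_0,\ V\in\cV_t. \label{master}
\end{equation}

Let $0<\alpha\le1/4$ and $p=1/(1-\alpha)$. For $f>0$ define
\[
\|f\|_Q=\big(E[(fe^{\alpha Q})^p]\big)^{1/p},\qquad g^2=\big(fe^{\alpha Q}/\|f\|_Q\big)^p .
\]
Suppose that $\partial_sf=L^*f+\alpha V_sf$ with $V_s\in\cV_t$. Since $g^2/f$ is proportional to $g^{2\alpha}e^{\alpha Q}$,
\[
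\frac d{ds}\log\|f\|_Q=\sum_b\Big\langle w_b\Big[\Big(\frac{g(\eta^b)}{g(\eta)}\Big)^{2\alpha}e^{\alpha\nabla_bQ}-1\Big]\Big\rangle_g+\alpha\av{V_s}_g .
\]
For $y>0$ and bounded $z$, the inequality of the arithmetic and geometric means gives
\[
y^{2\alpha}e^{\alpha z}\le2\alpha y+(1-2\alpha)e^{\alpha z/(1-2\alpha)}\le1+2\alpha(y-1)+\alpha z+C\alpha^2z^2 .
\]
We also have $2E[gLg]=\av W_g-\cE$. By (\ref{long}) and (\ref{master}), we can therefore fix $\alpha$, independently of $N$, so that
\begin{equation}
\frac1\alpha\frac d{ds}\log\|f\|_Q\le\av{W+V_s+LQ+C\alpha\Gamma(Q)}_g-\cE\le-\tfrac12\cE+Ct^2N^d. \label{diss}
\end{equation}

First take $f=d\mu/d\nu$, $V_s=0$ and $t=t_0$. The left side vanishes, so $\cE\le CR$. By Jensen's inequality,
\[
1=Ef=\|f\|_Q\,\big\langle e^{-\alpha(\log g^2+Q)}\big\rangle_g\ge\|f\|_Q\,e^{-\alpha\av{\log g^2+Q}_g}.
\]
The average in the exponent is at most $C(\cE+1)$, by (\ref{ent}) and (\ref{long}). Hence
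\begin{equation}
\log\|d\mu/d\nu\|_Q\le CR. \label{renyi}
\end{equation}
Since $Q\ge0$, the R\'enyi divergence of order $p$ of $\mu$ from $\nu$ is $O(R)$, and so is the relative entropy.

Now start from $f=d\mu/d\nu$ with a general $V_s\in\cV_t$. By the Feynman--Kac formula, $Ef$ at time $1$ is the stationary average of $\exp\alpha\int_0^1V_s(\eta(s))\,ds$. Since $Ef\le\|f\|_Q$, Eqs.~(\ref{diss}) and (\ref{renyi}) give
\begin{equation}
\log\Big\langle\exp\Big(\alpha\int_0^1V_s(\eta(s))\,ds\Big)\Big\rangle\le Ct^2N^d. \label{BG}
\end{equation}
This is a Boltzmann--Gibbs principle for the steady state, with exponential moments.

\section{Correlation functions}

Let $\varphi$ be smooth on $\overline\Omega$, with $\cA^k\varphi=0$ on the plates for all $k\ge0$. This includes the $u_k$ and all smooth functions supported away from the plates. From now on constants may depend on $\varphi$. Put $\varphi_s=e^{s\cA}\varphi$. By elliptic regularity, $\|\varphi_s\|_{C^3}\le Ce^{-\theta_1s}$. The variance predicted by fluctuating hydrodynamics is
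\begin{equation}
\cC(\varphi)=2\int_0^\infty ds\int_\Omega\kappa\,\sigma(\bar n)\,|\nabla\varphi_s|^2 . \label{cov}
\end{equation}

Take $|\lambda|\le1$ and $t=\max(|\lambda|,t_0)$. The jumps of $X(\varphi_s)$ are $O(e^{-\theta_1s}/N)$. Expand their exponentials to second order; the remainder contributes a local term $O(|\lambda|^3e^{-\theta_1s}/N)$ for each bond. Equations (\ref{LX}) and (\ref{GX}) then give
\[
e^{-\lambda X(\varphi_s)}Le^{\lambda X(\varphi_s)}-\lambda X(\cA\varphi_s)=\lambda^2N^d\int_\Omega\kappa\,\sigma(\bar n)|\nabla\varphi_s|^2+\lambda C_2e^{-\theta_1s}V_s
\]
with a constant $C_2$ and $V_s\in\cV_t$.

Consider the exponential martingale built from the function $\lambda X(\varphi_s)$, evaluated at time $-s$, between the times $-s_0$ and $0$. Its mean is one. Let $s_0\to\infty$ at fixed $N$. By bounded convergence,
\begin{equation}
\av{e^{\lambda X(\varphi)-\lambda I_\lambda}}=e^{\lambda^2N^d\cC(\varphi)/2},\qquad I_\lambda=C_2\int_0^\infty e^{-\theta_1s}V_s(\eta(-s))\,ds. \label{exact}
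\end{equation}

Set $\beta=\alpha(1-e^{-\theta_1})/C_2$ and cut the time axis into unit intervals. Then $\pm\beta I_\lambda$ is a convex combination of time translates of exponents of the type in (\ref{BG}). By convexity and stationarity,
\begin{equation}
\log\av{e^{\pm\beta I_\lambda}}\le Ct^2N^d. \label{I}
\end{equation}

Let $\Psi(\lambda)=\log\av{e^{\lambda X(\varphi)}}$, and suppose that $\epsilon=|\lambda|/\beta\le1/2$. H\"older's inequality, with (\ref{exact}) and (\ref{I}), gives
\[
(1+\epsilon)\,\Psi\Big(\frac\lambda{1+\epsilon}\Big)-C\epsilon t^2N^d\le\tfrac12\lambda^2N^d\cC(\varphi)\le(1-\epsilon)\,\Psi\Big(\frac\lambda{1-\epsilon}\Big)+C\epsilon t^2N^d .
\]
Each map $\lambda\mapsto\lambda/(1\pm\epsilon)$ equals $\lambda+O(\lambda^2)$ and covers a fixed neighborhood of zero. Outside that neighborhood the trivial bound $|\Psi(\lambda)|\le C|\lambda|N^d$ suffices. We have thus proved our main result. \emph{For the models of Sec.~II, in any dimension and for any $n_\pm\in(0,1)$,}
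\begin{equation}
\boxed{\ \Big|\log\av{e^{\lambda X(\varphi)}}-\tfrac12\lambda^2N^d\,\cC(\varphi)\Big|\le C|\lambda|\,(R+\lambda^2N^d)\ } \label{main}
\end{equation}
\emph{for all real $\lambda$ and all large $N$, with $C$ independent of $\lambda$ and $N$.}

For $d\le3$, put $\lambda=zN^{-d/2}$ with $z$ fixed. The right side is then $O(RN^{-d/2})$ and tends to zero. Since $X$ is linear in $\varphi$, any finite collection of the variables $N^{-d/2}X(\varphi)$ converges, in law and with all joint moments, to a centered Gaussian vector. Its covariance is given by (\ref{cov}), and the higher correlation functions follow from Wick's rule.

The covariance converges at the same rate. Differentiating the martingale at $\lambda=0$ gives $X(\varphi)=M+I_0$, where $\av M=0$ and $\av{M^2}=\int_0^\infty\av{\Gamma(X(\varphi_s))}\,ds$. By (\ref{I}), $\av{I_0^2}\le CR^2$. The error terms of (\ref{GX}), multiplied by $t_0$, belong to $C\cV$. By (\ref{BG}) and Jensen's inequality, their steady average is $O(R/t_0)$, which is $O(RN^{d/2})$. Therefore
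\begin{equation}
N^{-d}\big[\av{X(\varphi)^2}-\av{X(\varphi)}^2\big]=\cC(\varphi)+\begin{cases}O(N^{-1/2}),&d=1,3,\\ O(N^{-1}\log N),&d=2.\end{cases} \label{rate}
\end{equation}

In any dimension, let $\lambda\to0$ with $\lambda\gg N^{-d/2}+RN^{-d}$. For $z>0$ and $\varphi\neq0$, Eq.~(\ref{main}) and the G\"artner--Ellis theorem give the moderate deviations
\begin{equation}
\frac1{\lambda^2N^d}\log\mu\big\{X(\varphi)\ge z\lambda N^d\big\}\longrightarrow-\frac{z^2}{2\,\cC(\varphi)} . \label{mdp}
\end{equation}

It remains to separate the long-range part of $\cC$. This last step is macroscopic, and it leads to the covariance known from \cite{Spo,MFT}. Two integrations by parts give
\[
\frac d{ds}\int_\Omega\chi(\bar n)\varphi_s^2=-2\int_\Omega\kappa\,\sigma(\bar n)|\nabla\varphi_s|^2+\int_\Omega S\varphi_s^2 ,
\]
where, by (\ref{prof}),
\begin{equation}
S=\nabla\cdot\kappa\nabla\sigma(\bar n)=\kappa\,D(\bar n)\Big(\frac{\sigma'}D\Big)'(\bar n)\,|\nabla\bar n|^2 . \label{S}
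\end{equation}
Let $G_s$ be the kernel of $e^{s\cA}$. Integrating over $s$ shows that $\cC$ has the kernel $\chi(\bar n)\,\delta(r-r')+B(r,r')$, with
\begin{equation}
B(r,r')=\int_0^\infty ds\int_\Omega dr''\,S(r'')\,G_s(r'',r)\,G_s(r'',r') . \label{B}
\end{equation}

For $s\le1$ one has $0\le G_s(r,r')\le Cs^{-d/2}e^{-|r-r'|^2/Cs}$ \cite{Aro}, and for $s\ge1$ the kernel decays exponentially. Under diffusive rescaling about an interior point $r$, it converges to the free heat kernel with diffusion coefficient $\kappa(r)D(\bar n(r))$. Rescale lengths in (\ref{B}) by $|r-r'|$ and times by $|r-r'|^2$. For $d\ge3$ dominated convergence applies. The leading term is $S/(2\kappa D)$ times the Green function of $-\nabla^2$ in $\mathbb R^d$. In three dimensions,
\begin{equation}
B(r,r')=\Big(\frac{\sigma'}D\Big)'(\bar n(r))\,\frac{|\nabla\bar n(r)|^2}{8\pi|r-r'|}+o\big(|r-r'|^{-1}\big)\qquad(r'\to r). \label{tail}
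\end{equation}

To compare with \cite{PR}, insert the dilute value $\chi=n$ and keep the first order in $D'$. The factor $(\sigma'/D)'$ becomes $D'/D$, and (\ref{tail}) has the form found there. The numerical coefficient printed in \cite{PR} for $d=3$ is twice ours. As a check on (\ref{tail}), constant $D$ and $\sigma=DT^2$ give $|\nabla T|^2/(4\pi|r-r'|)$, which is the heat conduction result quoted in that paper.

\section{Discussion}

Equations (\ref{main}) and (\ref{rate}) show that, for these lattice gases in $d\le3$, linearized fluctuating hydrodynamics gives the exact static correlations at any distance from equilibrium. Two mechanisms are responsible. Short wavelengths are equilibrated by the exchange of particles, as expressed by (\ref{short}). The finitely many remaining modes are brought back to the steady profile because $\Phi$ is increasing, as expressed by (\ref{macro}). Neither mechanism requires a small gradient. The weighted norm $\|\cdot\|_Q$ combines them in a single inequality, which is why no smallness condition of the kind used in \cite{GJMM} appears.

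The source of the long-range term is the curvature of the mobility as a function of $\Phi$. The medium alone creates no such term. For ideal particles with constant $D$, the macroscopic formula (\ref{S}) vanishes for every $\kappa$, in line with model B of \cite{PR}.

For the lattice gases studied here, $B$ is never identically zero when $n_-\ne n_+$. Indeed, suppose that $B=0$. Testing it against $\varphi_s$ and differentiating at $s=0$ gives $\int S\varphi^2=0$ for all $\varphi$, so $S=0$. Then $\sigma'/D$ is constant between $n_-$ and $n_+$, and hence on $[0,1]$, since $\sigma$ and $D$ are polynomials. This makes $\sigma$ monotone, which is impossible because $\sigma(0)=\sigma(1)=0$ and $\sigma>0$ in between.

The sign of the correlations need not be that of simple exclusion. For the rates (\ref{lin}) one finds
\begin{equation}
\Big(\frac{\sigma'}D\Big)'=\frac{1+a}{(1+an)^2}-3 .
\end{equation}
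If $0\le a\le2$, then $B\le0$ everywhere. If $a>2$, the amplitude in (\ref{tail}) changes sign at the density $n_*=[\sqrt{(1+a)/3}-1]/a$. A homogeneous three-dimensional sample with $n_-<n_*<n_+$ thus has a positive $1/r$ tail in its dilute part and a negative one in its dense part.

The derivation has definite limits. It uses strictly positive gradient rates, an isotropic $D$, product equilibrium states and the reservoirs of Sec.~II. The correlations are tested against smooth functions, so the limit $N\to\infty$ precedes the limit in (\ref{tail}). For $d\ge4$ we obtain (\ref{main}) and (\ref{mdp}), but not the central limit theorem. Nongradient dynamics and the hydrodynamic interactions of real suspensions are not covered.

\end{document}
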